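\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\title{On the number of Steiner symmetrizations needed to round a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any $\delta>0$, a convex body in $\R^n$ with the volume of the unit ball can be brought within distance $O(n^{-1/360})$ of that ball by $(3+\delta)n$ Steiner symmetrizations. If the body only has to lie between two balls of bounded ratio, then $(1+\delta)n$ symmetrizations suffice, and the factor $1$ is best possible. The first step, which starts from the isotropic position, reduces the problem to a body that is essentially a product of balls as far as volume is concerned. Secondly, the ellipsoid around this product is rounded. Finally, a random orthonormal basis removes the remaining dents and spikes.
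\end{abstract}

\section{Introduction}

Suitably repeated Steiner symmetrizations drive any convex body to a ball. The number of steps required has been studied since the work of H. Hadwiger \cite{Had52}; see the survey of G. Bianchi and P. Gronchi \cite{BiG23}. Here we show that this number stays linear in the dimension even if the error tends to zero as a power of the dimension. For convex bodies in general we refer to R. Schneider \cite{Sch14}, and for their high dimensional theory to S. Artstein-Avidan, A. Giannopoulos and V.D. Milman \cite{AGM15}.

Let $o$ be the origin, $|\cdot|$ the Euclidean norm, and $B^n$ the unit ball of $\R^n$, whose volume is $\kappa_n$. For a unit vector $u$, the Steiner symmetral $S_uK$ of a convex body $K$ is obtained by sliding each chord parallel to $u$ along its line until its midpoint lies in $u^\bot$. For $n\geq 2$ and $R>1$, let $s(n,R)$ be the least $N$ such that any convex body of volume $\kappa_n$ in $\R^n$ can be transformed by at most $N$ symmetrizations into a body $K'$ with
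$$
R^{-1}B^n\subset K'\subset RB^n .
$$

Hadwiger's bound for $s(n,1+\varepsilon)$ is superexponential in $n$. J. Bourgain, J. Lindenstrauss and V.D. Milman \cite{BLM89} obtained a bound of order $n\log n$ for a large absolute constant $R$. B. Klartag and V.D. Milman \cite{KlM03} proved that there is an absolute constant $R_0$ such that
\begin{equation}\label{KM}
s(n,R_0)\leq 3n\quad\mbox{for all }n\geq 2.
\end{equation}
They also showed that $3$ can be replaced by any number larger than $2$, at the expense of $R_0$. For $R$ close to $1$, the best published estimate is
$$
s(n,1+\varepsilon)\leq cn^4\log^2(1/\varepsilon),
$$
due to B. Klartag \cite{Kla04}, who conjectured the bound $cn\log(1/\varepsilon)$.

More is known about Minkowski symmetrization, which acts linearly on support functions. By B. Klartag \cite{Kla02}, $5n$ Minkowski symmetrizations produce a ball up to an error that tends to zero as $n\to\infty$. Our main result is the counterpart of this theorem for Steiner symmetrization.

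\begin{theo}\label{main}
For any $\delta\in(0,1)$, there exists $\gamma>0$ depending only on $\delta$ such that for all $n\geq 2$,
$$
s\left(n,1+\gamma n^{-1/360}\right)\leq(3+\delta)n .
$$
\end{theo}

Thus for $\varepsilon\geq\gamma n^{-1/360}$, the factor $\log(1/\varepsilon)$ in the conjectured bound is not needed at all. We made no effort to optimize the exponent, and we do not treat smaller $\varepsilon$.

In the other direction, we always have
\begin{equation}\label{lower}
s(n,R)\geq n-1 .
\end{equation}
Indeed, take an ellipsoid of volume $\kappa_n$ with $n-1$ semi-axes equal to $2R$. Given $n-2$ directions, some unit vector is orthogonal to all of them and to the short axis. The support function at this vector is $2R$, and the symmetrizations do not change it.

Therefore \cite{KlM03} leaves the asymptotic factor for large $R$ between $1$ and $2$. We determine it.

\begin{theo}\label{iso}
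For any $\delta\in(0,1)$, there exists $R>1$ depending only on $\delta$ such that for all $n\geq 2$,
$$
n-1\leq s(n,R)\leq(1+\delta)n .
$$
\end{theo}

We do not know whether the factor $3$ in Theorem~\ref{main} is optimal.

We mention some related work. Lower bounds in terms of $\varepsilon$ are due to G. Bianchi and P. Gronchi \cite{BiG03}. Rates for random directions are given by D. Coupier and Yu. Davydov \cite{CoD14}, and by A. Burchard and M. Fortier \cite{BuF13}. The latter authors ask whether it helps to use random orthonormal bases, or to adapt the directions to the initial data. Both devices are used below. Independent uniform directions could not give Theorem~\ref{main}, since $N$ of them multiply the expected squared distance between $o$ and the centre of a ball only by $(1-\frac1n)^N$.

We use isotropic position, as does the method of K.J. B\"or\"oczky \cite{Bor10} for the stability of the Blaschke-Santal\'o inequality. He combines Steiner symmetrizations with affine maps. The body is put into isotropic position, given rotational symmetry by Schwarz rounding, and then renormalized along its axis, while its roundness is tracked by an integral quantity. His aim is to stay far from ellipsoids. Ours is the opposite. Schwarz rounding is too expensive for us, but a single orthonormal basis imitates it in many subspaces at once, and affine maps cost nothing between whole bases. This yields our main tool.

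\begin{theo}\label{rounding}
Let $\delta\in(0,1)$, and let $K$ be a convex body of volume $\kappa_n$ in $\R^n$. There are at most $(1+\delta)n$ Steiner symmetrizations that transform $K$ into an $o$-symmetric body $K'$, and an $o$-symmetric ellipsoid $E$ of volume $\kappa_n$, such that
$$
{\rm vol}(K'\cap E)\geq\exp\left(-\gamma n^{59/60}\right)\kappa_n ,
$$
where $\gamma$ depends only on $\delta$.
\end{theo}

Section~\ref{sectools} collects the tools. Theorem~\ref{iso} is proved in Section~\ref{seciso}. There we follow \cite{KlM03} in splitting off low dimensional pieces, with the quotient of subspace technique of V.D. Milman \cite{Mil85}. The new point is that one basis can serve both to split the body and to round it.

Section~\ref{secrandom} estimates from inside the symmetral along a random basis. Random bases, and the separation of large and small coordinates, are familiar from Minkowski symmetrization \cite{Kla02}. The shifts in Lemma~\ref{core} are in the spirit of the games of J. Spencer \cite{Spe77}, and of R.V. Kohn and S. Serfaty \cite{KoS06}. Theorems~\ref{rounding} and \ref{main} are proved in Sections~\ref{secrounding} and \ref{secmain}, respectively.

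\section{Some tools}\label{sectools}

The letters $c$ and $C$ stand for positive absolute constants, and $\gamma$ for a constant depending only on the indicated parameters. Their values may change from line to line. Ellipsoids are $o$-symmetric.

For a linear subspace $X$, we write $P_X$ for the orthogonal projection onto $X$, and $B_X$ and $S(X)$ for its unit ball and unit sphere. The invariant probability measure on any sphere is $\sigma$. Lebesgue measure in the subspace at hand is $V(\cdot)$, a point having measure $1$ in dimension zero. The support function, gauge and polar of $K$ are $h_K$, $\|\cdot\|_K$ and $K^o$.

\subsection{Isotropic position}

Let $K$ have volume $\kappa_n$ and centroid $o$. Choose a volume preserving linear map $\Phi$ such that $\int_{\Phi K}\langle u,x\rangle^2dx$ does not depend on $u\in S^{n-1}$. B. Klartag and J. Lehec \cite{KlL25} proved that isotropic constants are bounded by an absolute constant, which means that $\int_{\Phi K}|x|^2dx\leq C\kappa_n$. By the Markov inequality, the ellipsoid $E=\Phi^{-1}B^n$ satisfies
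\begin{equation}\label{legendre}
V(K\cap c_0E)\geq\kappa_n/2
\end{equation}
for an absolute constant $c_0\geq1$.

For $a\geq1$, we call an ellipsoid $E$ an \emph{$a$-ellipsoid} of $K$ if $K$ has centroid $o$, $V(K)=V(E)=\kappa_n$, and $V(K\cap E)\geq a^{-n}\kappa_n$. The ellipsoid in (\ref{legendre}) is a $2c_0$-ellipsoid.

We put $K_-=K\cap(-K)$ and $K_+=K-K$, so that $K_-\subset K\subset K_+$. If $K$ has centroid $o$, then $V(K_-)\geq2^{-n}V(K)$ by V.D. Milman and A. Pajor \cite{MiP00}, and $V(K_+)\leq4^nV(K)$ by the Rogers-Shephard inequality. Let $N(A,A')$ be the least number of translates of $A'$ that cover $A$. The next two lemmas are standard.

\begin{lemma}\label{cover}
If $E$ is an $a$-ellipsoid of $K$, then $N(K_+,E)$, $N(E,K_-)$ and $N(K_-^o,E^o)$ are at most $(72a)^n$.
\end{lemma}

\begin{proof}
For $o$-symmetric convex bodies $A$ and $A''\subset A'$, we have $N(A,A')\leq V(2A+A'')/V(A'')$ and $V(A)\leq N(A,A')V(A\cap A')$. Taking $A''=K_+\cap E$ gives $N(K_+,E)\leq(12a)^n$. It follows that $V(K_-\cap E)\geq(24a)^{-n}\kappa_n$, and hence $N(E,K_-)\leq(72a)^n$. Finally, $2K_-^o+E^o\subset3(K_-\cap E)^o$, and the last body has volume at most $(72a)^n\kappa_n$ by the Blaschke-Santal\'o inequality.
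\end{proof}

Covering numbers do not increase under projections. Moreover, by Brunn's theorem,
\begin{equation}\label{brunn}
V(A\cap X)\leq N(A,A')\,V(A'\cap X)
\end{equation}
for $o$-symmetric convex bodies $A,A'$ and any subspace $X$.

\begin{lemma}\label{vr}
Let $A$ be an $o$-symmetric convex body and $E$ an ellipsoid in a space of dimension at most $n$, with $N(A,E)\leq b^n$. If $1\leq\ell<\dim X$, then the subspace $X$ has a subspace $Y$ of codimension $\ell$ with $A\cap Y\subset(8\pi b)^{n/\ell}E$.
\end{lemma}

\begin{proof}
The volume ratio theorem of S.J. Szarek and N. Tomczak-Jaegermann (see \cite{Pis89}, Theorem~6.1) states the following. If a $d$-dimensional $o$-symmetric convex body $A_0$ contains an ellipsoid $E_0$ with $V(A_0)\leq v^dV(E_0)$, then $A_0\cap Y\subset(4\pi v)^{d/\ell}E_0$ for some $Y$ of codimension $\ell$. We apply it to $A_0=(A+E)\cap X$ and $E_0=E\cap X$, for which $v^d=2^db^n$ is admissible by (\ref{brunn}).
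\end{proof}

\subsection{Steiner symmetrization}

The map $S_u$ preserves volume, inclusion and $o$-symmetry. It commutes with dilations, fixes $B^n$, and takes ellipsoids to ellipsoids. If $u$ lies in a subspace $T$, then $S_u$ acts on each translate of $T$ separately.

For an orthonormal system $U=(u_1,\ldots,u_k)$ and $z\in\R^k$, let
$$
S_U=S_{u_k}\circ\cdots\circ S_{u_1}\quad\mbox{and}\quad Uz=\sum_{i=1}^kz_iu_i .
$$
The body $S_UK$ is symmetric through each $u_i^\bot$. As $S_u(K+v)=S_uK+P_{u^\bot}v$, a sequence of symmetrizations containing a whole orthonormal basis in consecutive positions gives the same result for all translates of $K$. Since $S_uK$ lies in the Minkowski average of $K$ and its mirror image, we have
\begin{equation}\label{mink}
h_{S_UK}(Uz)\leq2^{-k}\sum_{\omega\in\{\pm1\}^k}h_K\Big(\sum_i\omega_iz_iu_i\Big).
\end{equation}

Let $U$ be an orthonormal basis of a subspace $T$, and let $K$ be $o$-symmetric. Then $S_UK$ is symmetric through $T$ and $T^\bot$, so its projections onto these subspaces are its sections. Therefore
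\begin{equation}\label{split}
\tfrac12\big(S_U(K\cap T)+P_{T^\bot}K\big)\subset S_UK\subset S_U(K\cap T)+P_{T^\bot}K .
\end{equation}
For ellipsoids $E_1,E_2$ in orthogonal subspaces, let $E_1\oplus E_2$ be the ellipsoid whose squared gauge is the sum of their squared gauges. For an ellipsoid $E$, the same symmetry gives
\begin{equation}\label{splitE}
S_UE=S_U(E\cap T)\oplus P_{T^\bot}E .
\end{equation}
We write $\det E$ for the product of the semi-axes of $E$.

\begin{lemma}\label{basis}
{\rm(i)} For any ellipsoid $E$, there is an orthonormal basis $U$ such that $S_UE$ is a ball.

{\rm(ii)} For any orthonormal basis $U$ and volume preserving linear map $\Phi$, there are an orthonormal basis $U'$ and a volume preserving linear map $\Psi$ such that $S_{U'}(\Phi K)=\Psi S_UK$ for all $K$.
\end{lemma}

\begin{proof}
For (i), let $\det E=1$, and choose a unit vector $u_1\in\partial E$. By (\ref{splitE}), $S_{u_1}E=[-u_1,u_1]\oplus P_{u_1^\bot}E$, and we use induction.

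For (ii), let $U'$ be the Gram-Schmidt orthonormalization of $\Phi U$. After an orthogonal map, we may assume that $U=U'$ is the standard basis and $\Phi$ is upper triangular. Then $\Phi$ is the product of a diagonal map, which commutes with $S_U$, and of shears that add to $x_i$ a linear function of $x_{i+1},\ldots,x_n$. Such a shear commutes with $S_{u_j}$ for $j<i$, and is undone by $S_{u_i}$.
\end{proof}

By (i) and John's theorem, $s(n,n)\leq n$. Hence the three theorems hold in bounded dimension, and \emph{from now on $n$ is assumed to be large}, depending on $\delta$.

To find points of $S_UK$, we use the following notion. For $z\in\R^k$, a \emph{$z$-tree} is a family of points
$$
\sum_{i=1}^k(m_i+\omega_iz_i)u_i,\qquad\omega\in\{\pm1\}^k,
$$
where the real number $m_i$ may depend on $\omega_{i+1},\ldots,\omega_k$, but not on the other signs. Translating a $z$-tree within the span of $U$ gives a $z$-tree.

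\begin{lemma}\label{tree}
If $y$ is orthogonal to $U$, and $K$ contains the translate of a $z$-tree by $y$, then $y+Uz\in S_UK$.
\end{lemma}

\begin{proof}
By induction, $S_{u_{k-1}}\cdots S_{u_1}K$ contains the two points $y+\sum_{i<k}z_iu_i+(m_k\pm z_k)u_k$. So its chord through them has length at least $2|z_k|$.
\end{proof}

Let $\Gamma_k$ be the set of points of $B^k$ whose coordinates are non-negative multiples of $1/k$. It has at most $(k+1)^k$ elements. If $|z|\leq1-k^{-1/2}$, then rounding each $|z_i|$ up gives a point of $\Gamma_k$.

\subsection{Spherical means}

We use concentration of measure in the following form (see \cite{AGM15}). If $f$ is $L$-Lipschitz on $S^{d-1}$, $d\geq2$, and has mean zero, then
\begin{equation}\label{conc}
\int e^{\lambda f}d\sigma\leq e^{C\lambda^2L^2/d}\quad\mbox{for all }\lambda\in\R .
\end{equation}
In particular, $\sigma(f\geq t)\leq e^{-cdt^2/L^2}$ for $t>0$, and $\int|f|\,d\sigma\leq CL/\sqrt d$. We also recall that $B^k$ and $S^{k-1}$ have $\frac1n$-nets of at most $(3n)^k$ points.

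Let $\C(X)$ be the class of convex functions on $X$ with $1$-Lipschitz gradient. For such a function $g$ and a subspace $F\subset X$, put
$$
\bar g(w,F,r)=\int_{S(F)}g(w+r\theta)\,d\sigma(\theta).
$$
The function $f(r)=\bar g(w,F,r)$ is even and convex, and $f'$ is $1$-Lipschitz. Hence $0\leq f'(r)\leq r$ for $r\geq0$, and so
\begin{equation}\label{mono}
0\leq f(r')-f(r)\leq\tfrac12(r'^2-r^2)\quad\mbox{for }0\leq r\leq r'.
\end{equation}
For $r>0$, the difference $\sqrt{r^2+t^2}-r$ is non-negative and lies between $\frac{t^2}{2r}-\frac{t^4}{8r^3}$ and $\frac{t^2}{2r}$. Thus with $q=f'(r)/r\in[0,1]$,
\begin{equation}\label{quad}
\Big|f\big(\sqrt{r^2+t^2}\big)-f(r)-\frac q2t^2\Big|\leq\frac{t^4}{8r^2}.
\end{equation}

\section{Proof of Theorem~\ref{iso}}\label{seciso}

In this section, $E$ is an $a$-ellipsoid of $K$, and $\gamma$ depends on $a$ and $\delta$. We put
$$
\ell=\lfloor\delta n/27\rfloor\quad\mbox{and}\quad\ell'=\lfloor\ell^2/n\rfloor .
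$$
Let $\lambda_1\leq\ldots\leq\lambda_n$ be the semi-axes of $E$. Let $T_-$ and $T_+$ be spanned by the first $\ell$ and the last $\ell$ axes, and let $H_0=(T_-+T_+)^\bot$. For an $\ell$-dimensional subspace $T$, we write $D_T$ for the ball in $T$ with the same volume as $E\cap T$.

\begin{lemma}\label{prep}
There is an orthogonal decomposition $H_0=T_0+H$ with $\dim T_0=\ell$, and there are at most $21\ell$ symmetrizations in directions orthogonal to $H$, with the following properties. They transform $E$ into
$$
E'=D\oplus P_HE,\quad\mbox{where }D=D_{T_+}\oplus D_{T_-}\oplus D_{T_0},
$$
and they transform $K$ into a body $K'$ with
$$
\gamma^{-1}E'\subset K'\subset\gamma(D+P_HK_+).
$$
\end{lemma}

\begin{proof}
By Lemmas~\ref{cover} and \ref{vr}, $H_0$ has a subspace $H$ of codimension $\ell$ with $K_-^o\cap H\subset\gamma E^o$. Taking polars in $H$ gives
\begin{equation}\label{inner}
\gamma^{-1}P_HE\subset P_HK_- .
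\end{equation}

Let $U$ be an orthonormal basis of $T_+$ with $S_U(E\cap T_+)=D_{T_+}$. By Lemma~\ref{cover} and (\ref{brunn}), we have $V(K_-\cap T_+)\geq\gamma^{-\ell}V(D_{T_+})$ and $V(K_+\cap T_+)\leq\gamma^\ell V(D_{T_+})$. We apply $S_U$, and then use (\ref{KM}) twice within $T_+$: first for $S_U(K_-\cap T_+)$, and then for the current image of $S_U(K_+\cap T_+)$. By (\ref{split}) and (\ref{splitE}), after these at most $7\ell$ steps,
\begin{itemize}
\item $E$ has become $D_{T_+}\oplus P_{T_+^\bot}E$,
\item the image of $K_-$ contains $\gamma^{-1}(D_{T_+}+P_{T_+^\bot}K_-)$,
\item the image of $K_+$ lies in $\gamma(D_{T_+}+P_{T_+^\bot}K_+)$.
\end{itemize}
Symmetrizations in directions orthogonal to $T_+$ act only on the second summands, and these satisfy the same covering estimates as before. So we may repeat the argument with $T_-\subset T_+^\bot$, and then with $T_0\subset H_0$. Here the projections of $E$ onto $T_+^\bot$ and $H_0$ are also its sections, hence the balls that arise are $D_{T_-}$ and $D_{T_0}$. The lemma now follows from $K_-\subset K\subset K_+$ and (\ref{inner}).
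\end{proof}

For later use, we prove more than Theorem~\ref{iso} requires.

\begin{prop}\label{isoprop}
There are at most $(1+\delta)n$ symmetrizations, including a whole orthonormal basis in consecutive positions, that transform $E$ into $B^n$, and $K$ into a body lying between $\gamma^{-1}B^n$ and $\gamma B^n$.
\end{prop}

\begin{proof}
We first apply Lemma~\ref{prep}, and put $L=D+P_HK_+$. Then $N(L,2E')\leq(72a)^n$. By Lemma~\ref{vr}, applied to $P_HK_+$ and $P_HE$, there is an $\ell'$-dimensional subspace $W_0\subset H$ such that
\begin{equation}\label{outer}
L\cap W_0^\bot\subset\gamma E'.
\end{equation}

We claim that for some $\ell$-dimensional subspace $W_1\subset T_-+T_+$, the subspace $W=W_0+W_1$ satisfies
\begin{equation}\label{det}
\det P_WE'=1 .
\end{equation}
We have $P_WE'=P_{W_1}D\oplus P_{W_0}E$. Let $a_i=\log\lambda_i$, so that $\sum a_i=0$. As $W_0\subset H_0$, the number $\log\det P_{W_0}E$ lies between $\ell'a_{\ell+1}$ and $\ell'a_{n-\ell}$. The sum $\sum_{i>n-\ell}a_i$ is non-negative, and
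$$
\sum_{i>n-\ell}a_i\geq\frac{\ell}{n-\ell}\sum_{i>\ell}a_i=-\frac{\ell}{n-\ell}\sum_{i\leq\ell}a_i\geq-\frac{\ell^2}{n-\ell}\,a_{\ell+1}.
$$
Hence this sum is at least $-\ell'a_{\ell+1}$, whatever the sign of $a_{\ell+1}$. Therefore $\det P_WE'\geq1$ if $W_1=T_+$. In the same way, $\det P_WE'\leq1$ if $W_1=T_-$. Since the Grassmannian is connected, the claim follows.

Let $Z=W^\bot$. As $\det E'=1$, (\ref{det}) gives $\det(E'\cap Z)=1$. We choose orthonormal bases $U$ of $Z$ and $U'$ of $W$ such that
$$
S_U(E'\cap Z)=B_Z\quad\mbox{and}\quad S_{U'}(P_WE')=B_W .
$$
By (\ref{splitE}), $S_{U'}S_UE'=B^n$, so $S_{U'}S_UK'\supset\gamma^{-1}B^n$. On the other hand, $Z\subset W_0^\bot$, and thus (\ref{split}) and (\ref{outer}) yield
$$
S_{U'}S_UL\subset\gamma B_Z+S_{U'}(P_WL).
$$
By (\ref{det}) and the bound on $N(L,2E')$, we have $V(P_WL)\leq(144a)^nV(B_W)$, and this is at most $\gamma^{\dim W}V(B_W)$. By (\ref{KM}), at most $6\ell$ further symmetrizations within $W$ put the image of $L$ into $\gamma B^n$. We have used at most $n+27\ell$ steps.
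\end{proof}

To prove Theorem~\ref{iso}, we may assume that $K$ has centroid $o$, because the sequence in Proposition~\ref{isoprop} contains a whole basis. We apply that proposition to the ellipsoid in (\ref{legendre}). The lower bound is (\ref{lower}). \qed

\section{Symmetrization along a random basis}\label{secrandom}

We fix $\beta=1/25$. Random orthonormal bases are distributed according to Haar measure. The failure probability in the next lemma is much smaller than $k^{-k}$, and this is what will allow us to treat all $z$ at once.

\begin{lemma}\label{core}
Let $k$ be large, let $g\in\C(\R^k)$, and let $z\in B^k$ satisfy $|z_i|\leq k^{\beta-1/2}$ for all $i$. Put $\lambda=\bar g(o,\R^k,|z|)+Ck^{-\beta}$. With probability at least $1-\exp(-k^{3/2})$, a random orthonormal basis $U$ of $\R^k$ has the following two properties.
\begin{itemize}
\item[\rm(i)] There is a $z$-tree on which $g\leq\lambda$.
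\item[\rm(ii)] The average of $g$ over the $2^k$ points $\sum_i\omega_iz_iu_i$ is at most $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
We first consider a single direction. Fix a subspace $X$ of dimension $d\geq3$, a point $w$, and numbers $r>0$ and $\zeta\in\R$. Put $\alpha=k^{-\beta}$, $t_0=2|\zeta|/\alpha$ and $f(t)=\bar g(w,X,t)$. For $u\in S(X)$, define
$$
\varphi_u(t)=\bar g(w+tu,X\cap u^\bot,r)\quad\mbox{and}\quad\chi_s(u)=\varphi_u'(s)-\varphi_u'(0).
$$
The mean of $\varphi_u(t)$ over $u$ is $f(\sqrt{r^2+t^2})$, and the mean of $\varphi'_u(0)$ is zero. Writing $\bar\chi_s$ for the mean of $\chi_s$, we set
$$
\xi(u)=\varphi_u(0)-f(r)+\int_{-t_0}^{t_0}|\chi_s(u)-\bar\chi_s|\,ds .
$$
Since $\varphi_u(t)=\varphi_u(0)+t\varphi_u'(0)+\int_0^t\chi_s(u)\,ds$, comparison with the mean of this identity gives
\begin{equation}\label{xi}
\varphi_u(t)\leq f\big(\sqrt{r^2+t^2}\big)+t\varphi_u'(0)+\xi(u)\quad\mbox{for }|t|\leq t_0 .
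\end{equation}

Next we show that $\xi$ is small. Rotate $u$ at unit speed towards a unit vector $v\in X\cap u^\bot$. A point $\theta\in S(X\cap u^\bot)$ then has velocity $-\langle\theta,v\rangle u$, so the derivative of $\varphi_u(0)$ is
$$
-r\int\langle\theta,v\rangle\langle\nabla g(w+r\theta),u\rangle\,d\sigma(\theta).
$$
Pairing $\theta$ with its mirror image through $v^\bot$ bounds the absolute value of this by $r^2\int\langle\theta,v\rangle^2d\sigma=r^2/(d-1)$. Moreover,
$$
\chi_s(u)=\int\langle\nabla g(w+su+r\theta)-\nabla g(w+r\theta),u\rangle\,d\sigma(\theta).
$$
The difference of the gradients has length at most $|s|$, and moves with speed at most $|s|+2r|\langle\theta,v\rangle|$. Hence $\chi_s$ has Lipschitz constant at most $2|s|+2r/\sqrt{d-1}$ in the geodesic metric. So $\xi$ is $\Lambda$-Lipschitz for $\Lambda=C(t_0^2+r^2/d)$, and its mean is at most $C\Lambda/\sqrt d$. By (\ref{conc}),
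\begin{equation}\label{xiexp}
\int e^{\mu\xi}d\sigma\leq\exp\left(C\mu\Lambda/\sqrt d+C\mu^2\Lambda^2/d\right)\quad\mbox{for }\mu>0 .
\end{equation}

We claim that there is $m$, depending measurably on the data, such that for both signs,
\begin{equation}\label{step}
\varphi_u(m\pm\zeta)\leq f\big(\sqrt{r^2+\zeta^2}\big)+\frac{\alpha\zeta^2}2+\frac{t_0^4}{4r^2}+\xi(u).
\end{equation}
Let $b=\varphi_u'(0)$. If $|b|>|\zeta|$, we take $m=-b$. As $\varphi_u'$ is $1$-Lipschitz, we obtain
$$
\varphi_u(m\pm\zeta)\leq\varphi_u(0)+\tfrac12(\zeta^2-b^2)\leq f(r)+\xi(u).
$$
If $|b|\leq|\zeta|$, we take $m=-b/(q+\alpha)$ with the $q$ of (\ref{quad}). At $t=m\pm\zeta$, we have $|t|\leq t_0$ and $bt+\frac12(q+\alpha)t^2\leq\frac12(q+\alpha)\zeta^2$. So (\ref{step}) follows from (\ref{xi}) and two applications of (\ref{quad}).

Now we reveal the basis in the order $u_k,\ldots,u_1$. Given $u_{j+1},\ldots,u_k$, the vector $u_j$ is uniform in the unit sphere of their orthogonal complement $X_j$. For a sign vector $\omega$, put
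$$
w_j=\sum_{i>j}(m_i+\omega_iz_i)u_i,\qquad\rho_j^2=k^{-\beta}+\sum_{i\leq j}z_i^2,\qquad G_j=\bar g(w_j,X_j,\rho_j).
$$
Let $j_0=\lceil k^{1-3\beta}\rceil$. For $j>j_0$, we choose $m_j$ by (\ref{step}), with $X=X_j$, $w=w_j$, $r=\rho_{j-1}$, $\zeta=z_j$ and $u=u_j$. We write $\xi_j$ for the corresponding $\xi(u_j)$. Since $t_0^4/(4r^2)\leq4k^{7\beta-1}z_j^2$, we get
$$
G_{j-1}\leq G_j+2k^{-\beta}z_j^2+\xi_j .
$$
By convexity, $g(w_{j_0})\leq G_{j_0}$. For $j\leq j_0$, we take $m_j=-\langle\nabla g(w_j),u_j\rangle$, which gives $g(w_{j-1})\leq g(w_j)+z_j^2/2$. These last steps add at most $k^{-\beta}$ altogether. The points $w_0$ form a $z$-tree. Estimating $G_k$ by (\ref{mono}), we find that
\begin{equation}\label{sumxi}
g(w_0)\leq\bar g(o,\R^k,|z|)+4k^{-\beta}+\sum_{j>j_0}\xi_j .
\end{equation}

For $j>j_0$, we have $\Lambda\leq Ck^{4\beta-1}$. Therefore
$$
\sum_j\Lambda/\sqrt j\leq Ck^{-\beta}\quad\mbox{and}\quad\sum_j\Lambda^2/j\leq Ck^{8\beta-2}\log k .
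$$
For fixed $\omega$, we apply (\ref{xiexp}) conditionally at each step, and then the Markov inequality. This shows that $\sum\xi_j>Ck^{-\beta}$ has probability at most $\exp(-ck^{2-10\beta}/\log k)$. As $2-10\beta=1.6$, a union bound over $\omega$ proves (i), with room to spare in the probability.

For (ii), we repeat the process with all $m_j=0$. By (\ref{xi}),
$$
\tfrac12\big(\varphi_u(\zeta)+\varphi_u(-\zeta)\big)\leq f\big(\sqrt{r^2+\zeta^2}\big)+\xi(u).
$$
For $j\leq j_0$, the average of $g(w_j\pm z_ju_j)$ is at most $g(w_j)+z_j^2/2$. Hence (\ref{sumxi}) holds after averaging over $\omega$, and the same union bound applies.
\end{proof}

For $o\in{\rm int}\,K$, let $M(K)$ and $M^*(K)$ be the means of $\|\cdot\|_K$ and $h_K$ on $S^{n-1}$.

\begin{coro}\label{sandwich}
If $R^{-1}B^n\subset K\subset RB^n$, then some orthonormal basis $U$ satisfies
$$
\big(M(K)+CRn^{-1/50}\big)^{-1}B^n\subset S_UK\subset\big(M^*(K)+CRn^{-1/50}\big)B^n .
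$$
\end{coro}

\begin{proof}
Let $f$ be either $\|\cdot\|_K/R$ or $h_K/R$. It is non-negative, convex, positively homogeneous and $1$-Lipschitz. Let $\bar f$ be its mean on $S^{n-1}$, and let $\eta=n^{-\beta/2}=n^{-1/50}$. We claim that with probability at least $2/3$, properties (i) and (ii) of Lemma~\ref{core} hold for $f$ and all $z\in\Gamma_n$, with $\lambda=\bar f+C\eta$.

Given the claim, one basis works for both functions. We apply (i) and Lemma~\ref{tree} to the gauge, and (ii) and (\ref{mink}) to the support function. Since $S_UK$ is symmetric through each $u_i^\bot$, we can pass from $\Gamma_n$ to all $z$ with $|z|\leq1-n^{-1/2}$, and the corollary follows.

To prove the claim, let $I\subset\{1,\ldots,n\}$ have $i_0\leq n^{1-2\beta}$ elements, and let $F$ be the span of $\{u_i:i\in I\}$. For $\theta$ uniform in $S(F^\bot)$, let $Y$ be the maximum of $f$ on $S(F+\R\theta)$. The subspace $F+\R\theta$ is uniformly distributed, so (\ref{conc}) and a $\frac1n$-net give
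$$
{\rm Prob}(Y>\bar f+2\eta)\leq(3n)^{i_0+1}\exp(-cn^{1-\beta}).
$$
We have $Y\leq1$. By the Markov inequality and a union bound over $I$, with probability at least $5/6$,
\begin{equation}\label{sparse}
\E(Y\,|\,F)\leq\bar f+3\eta\quad\mbox{for all such }I.
\end{equation}

For $z\in\Gamma_n$, let $I=\{i:z_i>n^{\beta-1/2}\}$, which has at most $n^{1-2\beta}$ elements. Let $z'$ and $z''$ be the parts of $z$ in and outside $I$. For $w\in F^\bot$, define
$$
\tilde f(w)=\max_{v\in F,\,|v|\leq|z'|}f(w+v)\quad\mbox{and}\quad g(w)=\min_{w'\in F^\bot}\Big(\tilde f(w')+\frac{|w-w'|^2}{2\eta}\Big).
$$
As $\tilde f$ is convex and $1$-Lipschitz, we have $\tilde f-\eta/2\leq g\leq\tilde f$ and $\eta g\in\C(F^\bot)$. By homogeneity, $\bar g(o,F^\bot,|z''|)\leq\E(Y\,|\,F)$.

We condition on $\{u_i:i\in I\}$, and apply Lemma~\ref{core} to $\eta g$ and $z''$ in $F^\bot$, whose dimension is at least $n/2$. Outside an event of probability at most $\exp(-(n/2)^{3/2})$, properties (i) and (ii) hold for $\tilde f$ and $z''$ with $\lambda=\E(Y\,|\,F)+C\eta$. Adding the vectors $\sum_{i\in I}\omega_iz_iu_i$ turns a $z''$-tree into a $z$-tree, with $m_i=0$ for $i\in I$. By the definition of $\tilde f$, both properties therefore hold for $f$ and $z$ with the same $\lambda$. Now (\ref{sparse}) and a union bound over $\Gamma_n$ prove the claim.
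\end{proof}

\section{Proof of Theorem~\ref{rounding}}\label{secrounding}

The following operation is our substitute for Schwarz rounding. Let $g\in\C(X)$ tend to infinity at infinity. For a subspace $F\subset X$ and $r\geq0$, define
$$
g^{F,r}(y)=\min_{m\in F}\bar g(y+m,F,r),\qquad y\in X\cap F^\bot .
$$
This function is convex, tends to infinity, and is touched from above at each point by a quadratic function with identity Hessian. Thus $g^{F,r}\in\C(X\cap F^\bot)$.

The next lemma says that a sublevel set can be replaced by a product with a ball, losing only a polynomial factor in volume.

\begin{lemma}\label{block}
Let $X\subset\R^n$ have dimension $d$, let $k\geq\sqrt n$, and assume that $k=d$ or $k\leq d-2$. For $R\geq1$, put
$$
\varrho=7R\sqrt{k/n}\quad\mbox{and}\quad\tau=C\varrho^2\sqrt{(k\log n)/d}.
$$
Let $g$ be as above, and assume that $g\leq b$ on a measurable set $A\subset R\sqrt{d/n}\,B_X$ of positive measure. Then there are a $k$-dimensional subspace $F\subset X$, a number $r\in(0,\varrho]$, and a measurable set $A^*\subset R\sqrt{(d-k)/n}\,B_{X\cap F^\bot}$ such that
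$$
g^{F,r}\leq b+4\tau\mbox{ on }A^*\quad\mbox{and}\quad\kappa_kr^kV(A^*)\geq n^{-4}V(A).
$$
\end{lemma}

\begin{proof}
For $x\in A$, put
$$
\psi_x(v)=g(x+v)-g(x)-\langle\nabla g(x),v\rangle\quad\mbox{and}\quad\phi_x(s)=\bar g(x,X,s)-g(x).
$$
So $\phi_x(s)$ is the mean of $\psi_x$ on $sS(X)$. We call $x$ \emph{good} for $F$ if
\begin{gather}
\frac kd|x|^2\leq|P_Fx|^2\leq\frac{10k}d|x|^2,\label{good1}\\
|\psi_x(v)-\phi_x(|v|)|\leq\tau\quad\mbox{for all }v\in2\varrho B_F.\label{good2}
\end{gather}

Let $F$ be uniformly distributed. If $k<d$, then $|P_Fx|^2/|x|^2$ has a log-concave beta density with mean $k/d$. By Gr\"unbaum's inequality, it is at least its mean with probability at least $1/e$. Hence (\ref{good1}) has probability at least $\frac1e-\frac1{10}$, and it is trivial if $k=d$. The functions $\psi_x(v)$ and $\phi_x(|v|)$ are $2\varrho$-Lipschitz on $2\varrho B_X$. By (\ref{conc}) and a $\frac1n$-net of $B^k$, (\ref{good2}) has probability at least $\frac9{10}$ if the constant in $\tau$ is large.

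By the Fubini theorem, we can fix $F$ such that the set $A'$ of good points satisfies $V(A')\geq V(A)/6$. By (\ref{good1}), the projection of $A'$ onto $X\cap F^\bot$ lies in the ball of radius $R\sqrt{(d-k)/n}$, and each fibre $A'_y=A'\cap(y+F)$ has diameter at most $\varrho$.

Consider a non-empty fibre, and pick $x\in A'_y$. By (\ref{good2}), $A'_y-x$ is contained in
$$
J=\{v\in\varrho B_F:\,g(x)+\langle\nabla g(x),v\rangle+\phi_x(|v|)\leq b+\tau\}.
$$
Let $e\in S(F)$ be such that $P_F\nabla g(x)\in\R e$. The compact set $J$ has rotational symmetry around $\R e$. Let $s$ be the largest distance of a point of $J$ from this axis, attained at a point with $e$-coordinate $t$. Then
$$
V(A'_y)\leq2\varrho\kappa_{k-1}s^{k-1}.
$$
For $\theta\in S(F)$, we have $|te+s\theta|\leq2\varrho$, and (\ref{mono}) gives
$$
\phi_x(|te+s\theta|)\leq\phi_x\big(\sqrt{t^2+s^2}\big)+\varrho^2|\langle e,\theta\rangle| .
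$$
Averaging over $\theta$, and using (\ref{good2}) again, we deduce that
$$
g^{F,s}(y)\leq\bar g(x+te,F,s)\leq b+2\tau+\varrho^2/\sqrt k\leq b+3\tau .
$$
Let $r$ be the smallest element of $\{\varrho/n,2\varrho/n,\ldots,\varrho\}$ with $r\geq s$. By (\ref{mono}) and $\kappa_{k-1}\leq\sqrt k\,\kappa_k$,
\begin{equation}\label{class}
g^{F,r}(y)\leq b+4\tau\quad\mbox{and}\quad V(A'_y)\leq n^2\kappa_kr^k .
\end{equation}

For each of the $n$ values of $r$, let $A^*_r$ be the set of $y\in R\sqrt{(d-k)/n}\,B_{X\cap F^\bot}$ that satisfy (\ref{class}). These sets cover the projection of $A'$. Hence $V(A)/6\leq n^2\sum_r\kappa_kr^kV(A^*_r)$, and we choose the largest term.
\end{proof}

\begin{prop}\label{product}
Let $V(K)=\kappa_n$, $R^{-1}B^n\subset K$ and $V(K\cap RB^n)\geq\kappa_n/2$, where $R\geq1$. Then there are an orthonormal basis $U$ and an ellipsoid $E$ of volume $\kappa_n$ such that
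$$
V(S_UK\cap E)\geq\exp\left(-CR^2n^{59/60}\right)\kappa_n .
$$
\end{prop}

\begin{proof}
Let $p=\lfloor n^{1/10}\rfloor$, and write $n=k_1+\ldots+k_p$, where the $k_j$ differ by at most $1$. We start with $X_0=\R^n$, $A_0=K\cap RB^n$, and
$$
g_0(x)=\tfrac12\,{\rm dist}(x,K)^2,
$$
which lies in $\C(\R^n)$ and vanishes on $A_0$. Applying Lemma~\ref{block} $p$ times, we obtain orthogonal decompositions $X_{j-1}=F_j+X_j$ with $\dim F_j=k_j$, radii $r_j\leq7R\sqrt{k_j/n}$, and functions $g_j=g_{j-1}^{F_j,r_j}$ on $X_j$.

As $X_p=\{o\}$, the last function is a number. Summing the errors gives
$$
g_p\leq\frac{CR^2\sqrt{\log n}}p\sum_{j=1}^p\frac1{\sqrt{p-j+1}}\leq CR^2n^{-1/30}.
$$
The product of balls $P=r_1B_{F_1}+\ldots+r_pB_{F_p}$ satisfies
\begin{equation}\label{volP}
V(P)\geq n^{-4p}\kappa_n/2 .
\end{equation}

We show that a dilate of $S_UK$ by a factor close to $1$ contains a large part of $P$. Put
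$$
\Delta_j=\{z\in B^{k_j}:\,|z_i|\leq k_j^{\beta-1/2}\mbox{ for all }i\}.
$$
By (\ref{conc}), $V(\Delta_j)\geq\kappa_{k_j}/2$. We choose orthonormal bases $U_j$ of $F_j$, and finite sets $Y_{j-1}\subset X_{j-1}$, in the order $j=p,\ldots,1$, starting from $Y_p=\{o\}$.

Given $y\in Y_j$, let $m\in F_j$ attain the minimum that defines $g_j(y)$. For $z\in\Gamma_{k_j}\cap\Delta_j$, we apply Lemma~\ref{core} to the function $x\mapsto r_j^{-2}g_{j-1}(y+m+r_jx)$ on $F_j$, and use (\ref{mono}). With probability at least $1-\exp(-k_j^{3/2})$ over $U_j$, there is an $r_jz$-tree in $F_j$ whose translate by $y$ satisfies
$$
g_{j-1}\leq g_j(y)+Cr_j^2k_j^{-\beta}
$$
at each of its points. We let $Y_{j-1}$ be the union of these translated trees, one for each pair $(y,z)$. By induction, there are at most $(2n+2)^n$ pairs at each stage, while $k_j^{3/2}\geq cn^{1.35}$. So some $U_j$ works for all pairs.

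Let $U=(U_1,\ldots,U_p)$, and let $z^j\in\Gamma_{k_j}\cap\Delta_j$ for $j=1,\ldots,p$. Joining the trees above gives an $(r_1z^1,\ldots,r_pz^p)$-tree for $U$ on which
$$
g_0\leq g_p+C\sum_jr_j^2k_j^{-\beta}\leq CR^2n^{-1/30}.
$$
This tree lies in $K+CRn^{-1/60}B^n\subset(1+CR^2n^{-1/60})K$. By Lemma~\ref{tree},
$$
\sum_jr_jU_jz^j\in(1+CR^2n^{-1/60})S_UK .
$$
Rounding the coordinates up takes $(1-k_j^{-1/2})\Delta_j$ into $\Gamma_{k_j}\cap\Delta_j$. So the symmetries of $S_UK$ yield
$$
Q:=\lambda\sum_jr_jU_j\Delta_j\subset S_UK\quad\mbox{for }\lambda=\frac{1-n^{-2/5}}{1+CR^2n^{-1/60}} .
$$
Here $Q\subset\lambda P$ and $V(Q)\geq2^{-p}V(\lambda P)$.

The product $P$ is contained in the ellipsoid
$$
E_0=\Big\{x:\,\sum_j\frac{k_j}{n}\cdot\frac{|P_{F_j}x|^2}{r_j^2}\leq1\Big\}.
$$
By Stirling's formula,
$$
\frac{V(E_0)}{V(P)}=\frac{\kappa_nn^{n/2}}{\prod_j\kappa_{k_j}k_j^{k_j/2}}\leq n^p .
$$
Hence $V(\lambda E_0)\leq(2n)^pV(Q)\leq(2n)^p\kappa_n$. So the dilate $E$ of $E_0$ with volume $\kappa_n$ contains $(2n)^{-p/n}Q$, and so does $S_UK$. By (\ref{volP}), we conclude that $V(S_UK\cap E)\geq\lambda^nn^{-6p}\kappa_n$, which proves the proposition.
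\end{proof}

\begin{proof}[Proof of Theorem~\ref{rounding}]
The sequence we construct ends with a whole basis, so we may assume that $K$ has centroid $o$. We apply Lemma~\ref{prep} to the ellipsoid $E$ of (\ref{legendre}), and obtain $K'\supset\gamma^{-1}E'$ in at most $\delta n$ steps.

All directions used are orthogonal to $H$, so the volumes of the sections parallel to $H^\bot$ are unchanged. By (\ref{legendre}), the points $x\in K'$ with $P_Hx\in c_0P_HE$ therefore have volume at least $\kappa_n/2$. These points also satisfy $P_{H^\bot}x\in\gamma D$. Hence $V(K'\cap\gamma E')\geq\kappa_n/2$.

Let $\Phi$ be a volume preserving linear map with $\Phi B^n=E'$. Proposition~\ref{product} applies to $\Phi^{-1}K'$, with $R$ depending only on $\delta$, and gives a basis $U$ and an ellipsoid $\widetilde E$. By Lemma~\ref{basis}~(ii), $S_{U'}K'=\Psi S_U(\Phi^{-1}K')$ for an orthonormal basis $U'$ and a volume preserving linear map $\Psi$. The $o$-symmetric body $S_{U'}K'$ and the ellipsoid $\Psi\widetilde E$ have the required property.
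\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

To use Corollary~\ref{sandwich}, we need both $M$ and $M^*$ to be close to $1$. The bound on $M^*$ comes from a standard type of entropy computation.

\begin{lemma}\label{means}
Let $R\geq1$ and $n^{-1/2}\leq\varepsilon\leq\frac14$. Assume that $R^{-1}B^n\subset K\subset RB^n$, $V(K)=\kappa_n$ and $V(K\cap B^n)\geq e^{-\varepsilon n}\kappa_n$. Then, for some $\gamma$ depending only on $R$,
$$
M(K)\leq1+\gamma\varepsilon^{1/2}\quad\mbox{and}\quad M^*(K)\leq1+\gamma\varepsilon^{1/6}.
$$
\end{lemma}

\begin{proof}
In polar coordinates,
$$
e^{-\varepsilon n}\leq\int\min\{1,\|\theta\|_K^{-n}\}\,d\sigma\leq\sigma(\|\theta\|_K\leq1+4\varepsilon)+e^{-2\varepsilon n}.
$$
Thus $\sigma(\|\theta\|_K\leq1+4\varepsilon)\geq e^{-2\varepsilon n}$. Since the gauge is $R$-Lipschitz, (\ref{conc}) gives $M(K)\leq1+\eta$ for $\eta=CR\sqrt\varepsilon$. We may assume that $n^{-1/2}\leq\eta\leq1$, because $M^*(K)\leq R$ in any case.

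Put $s=\eta^{1/3}$, and let $\pi(x)$ be the point of $K$ nearest to $x/s$. This point maximizes $\langle x,y\rangle-s|y|^2/2$ over $y\in K$, and hence
$$
\langle x,\pi(x)\rangle\geq h_K(x)-sR^2/2 .
$$
The map $\pi$ is $\frac1s$-Lipschitz, and is the gradient of a convex function. Therefore $\Theta(x)=x+s^2\pi(x)$ is a bi-Lipschitz bijection, and almost everywhere
$$
\log\det\Theta'(x)\geq s^2(1-\tfrac s2)\,{\rm div}\,\pi(x).
$$

Let $G$ be a centred Gaussian vector with covariance $1/n$ times the identity. We have $1-\frac1n\leq\E|G|\leq1$, and the differential entropy of $G$ is $\frac n2\log\frac{2\pi e}n\geq\log\kappa_n$. Integration by parts gives $\E\,{\rm div}\,\pi(G)=n\,\E\langle G,\pi(G)\rangle$. So the differential entropy of $\Theta(G)$ is at least
$$
\log\kappa_n+ns^2(1-\tfrac s2)\Big((1-\tfrac1n)M^*(K)-\tfrac12sR^2\Big).
$$
On the other hand, $\E\|\Theta(G)\|_K\leq1+\eta+s^2$. Comparison with the probability density $n^ne^{-n\|x\|_K}/(n!\kappa_n)$ shows that the same entropy is at most
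$$
n(1+\eta+s^2)+\log(n!\,n^{-n}\kappa_n)\leq\log\kappa_n+n(s^2+2\eta).
$$
As $\eta=s^3$, the two bounds yield $M^*(K)\leq1+CR^2s$.
\end{proof}

Let $K$ be a convex body of volume $\kappa_n$. From now on, $\gamma$ depends only on $\delta$. By Theorem~\ref{rounding}, at most $(1+\frac\delta2)n$ symmetrizations produce an $o$-symmetric body $K_1$ such that
$$
V(K_1\cap E)\geq e^{-\varepsilon n}\kappa_n\quad\mbox{for }\varepsilon=\gamma n^{-1/60}
$$
and some ellipsoid $E$ of volume $\kappa_n$. As $n$ is large, $E$ is a $2$-ellipsoid of $K_1$.

By Proposition~\ref{isoprop}, at most $(1+\frac\delta2)n$ further symmetrizations take $E$ to $B^n$, and $K_1$ to a body $K_2$ with $R^{-1}B^n\subset K_2\subset RB^n$, where $R$ depends only on $\delta$. They take $K_1\cap E$ into $K_2\cap B^n$, and so
$$
V(K_2\cap B^n)\geq e^{-\varepsilon n}\kappa_n .
$$
By Lemma~\ref{means}, both $M(K_2)$ and $M^*(K_2)$ are at most $1+\gamma n^{-1/360}$. Finally, Corollary~\ref{sandwich} provides $n$ more symmetrizations, after which the body $K_3$ satisfies
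$$
\left(1+\gamma n^{-1/360}\right)^{-1}B^n\subset K_3\subset\left(1+\gamma n^{-1/360}\right)B^n .
$$
The total number of steps is at most $(3+\delta)n$, and Theorem~\ref{main} is proved. \qed

\end{document}
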